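# Kuhn's unbounded realization conjecture is false: the growth of the nilpotent filtration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuhn conjectured in 1995 that if every layer of the nilpotent filtration of $H^*(X;\mathbb F_p)$ is polynomial, then $H^*(X;\mathbb F_p)$ is locally finite. We disprove this at every prime and find the exact threshold. The degree of the $s$-th layer can equal $\lfloor cs\rfloor$ for any real $c>1$, while asymptotic slope at most $1$ forces local finiteness. We also prove a growth inequality for the layers of an arbitrary space. It gives a short new proof of Kuhn's strong realization conjecture.

## 1. Introduction

Fix a prime $p$. Cohomology has coefficients in $\mathbb F_p$. Let $\mathcal U$ be the category of unstable modules over the Steenrod algebra $\mathcal A$, with Krull filtration $\mathcal U_0\subset\mathcal U_1\subset\cdots$. The objects of $\mathcal U_0$ are the locally finite modules.

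Every $M\in\mathcal U$ has a nilpotent filtration, with layers $\mathrm{nil}_sM/\mathrm{nil}_{s+1}M=\Sigma^sR_sM$, where $R_sM$ is reduced. Lannes' functor $T_V$ turns the $s$-th layer into a functor
$$\rho_sM(V)=(T_VR_sM)^0$$
on finite-dimensional $\mathbb F_p$-vector spaces. Define the *profile* of $M$ and its running maximum by
$$w_M(s)=\deg\rho_sM\in\mathbb N\cup\{\infty\},\qquad d_M(s)=\max_{j\le s}w_M(j).$$
Equivalently, $w_M(s)$ is the least $n$ with $R_sM\in\mathcal U_n$. One has $M\in\mathcal U_n$ if and only if $w_M\le n$. For $M=H^*X$ we write $w_X$ and $d_X$.

Kuhn [K95] made three conjectures, of increasing strength, about an arbitrary space $X$.

1. *Realization conjecture.* If $H^*X$ is finitely generated over $\mathcal A$, then it is finite.
2. *Strong realization conjecture.* If $w_X$ is bounded, then $w_X=0$.
3. *Unbounded strong realization conjecture.* If $w_X(s)<\infty$ for all $s$, then $w_X=0$.

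For the third, see [K95, p. 326], [S01, Conjecture 0.2], [G, §2.3] and [CGPS, Conjecture 2].

### Previous results

The first two conjectures are theorems. They were proved for $p=2$ by Schwartz [S98, S01] and Dehon–Gaudens [DG], and for all primes by Gaudens–Schwartz [GS]. The best results towards the third were the following.

- Gaudens [G] proved it for $p=2$ when the Bockstein vanishes in high degrees.
- Cuong, Gaudens, Powell and Schwartz proved it when $w_X(s)-s$ is bounded above [CGPS, Theorem 1.4]. Their statement assumes that $\tilde H^*X$ is nilpotent and satisfies finiteness hypotheses.
- For $p=2$ and $X$ simply connected with $\tilde H^*X$ nilpotent of finite type, they proved $w_X(2)\ge 2w_X(1)$ when $w_X(1)<\infty$ [CGPS, Theorem 1.5]. Powell [Po] obtained further relations between the first two layers.

Kuhn's Example 0.11 in [K95], from the bar filtration of $K(\mathbb Z,3)$, shows that arbitrarily many initial layers can be polynomial and nonconstant.

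### New results

Call $\phi:\mathbb N\to\mathbb N$ *admissible* if $\phi(a+b)\ge\phi(a)+\phi(b)$ for all $a,b$, and $\phi(t)>t$ for at least one $t$. Examples are $s^2$, and $\lfloor cs\rfloor$ for $c>1$.

**Theorem A.** *For every prime $p$ and every admissible $\phi$, there is a simply connected space $X$ of finite type such that $\tilde H^*X$ is nilpotent, every $R_sH^*X$ is finitely generated over $\mathcal A$, and*
$$w_X=\phi .$$
*In particular, the unbounded strong realization conjecture is false.*

There are also counterexamples that are loop spaces, whose first nonconstant layer is any prescribed nonzero finite functor vanishing at $0$ (Theorem 4.3).

**Theorem B.** *For every space $X$ and every $s\ge0$,*
$$d_X(ps)\ \ge\ p\,d_X(s).$$

A bounded function satisfying this inequality is zero, so Theorem B contains the main theorem of [GS].

Define the *slope* of $X$ by $\sigma(X)=\limsup_s d_X(s)/s$.

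**Theorem C.** *Let $X$ be any space.*

1. *$H^*X$ is locally finite if and only if $\sigma(X)\le1$.*
2. *The set of slopes of spaces is exactly $\{0\}\cup(1,\infty]$.*
3. *If $d_X$ is finite-valued and nonzero, then $d_X\le\phi\le p\,d_X$ for some admissible $\phi$.*

Part 1 is the corrected form of Kuhn's conjecture, and part 2 shows that it is sharp. By part 3, Theorem A realizes every possible growth rate up to a factor $p$. We do not settle the weaker Conjecture 1 of [CGPS], in which the indecomposables of $H^*X$ are assumed to lie in some $\mathcal U_n$.

### Method

Let $B=B\mathbb Z/p$. Gaudens and Schwartz use the fact that $K(\mathbb Z/p,2)$ is built from the cells $\Sigma^jB^{\wedge j}$. We build spaces from cells $\Sigma^jB^{\wedge e}$, attached so as to kill the non-polynomial part of one layer after another. The difficulty is that new non-polynomial layers can appear in the infinite union, as they do for $K(\mathbb Z/p,2)$. Theorem 3.1 shows that this cannot happen if $e-j\to\infty$.

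## 2. Background

### Functors

Let $\mathcal V$ be the category of finite-dimensional $\mathbb F_p$-vector spaces. For $G:\mathcal V\to\mathrm{Ab}$, the cross effect $\mathrm{cr}_eG\subset G(\mathbb F_p^e)$ is the intersection of the kernels of the maps induced by the $e$ coordinate projections $\mathbb F_p^e\to\mathbb F_p^{e-1}$. It is a natural direct summand, and
$$G(\mathbb F_p^n)\cong\bigoplus_e(\mathrm{cr}_eG)^{\oplus\binom ne}. \tag{1}$$
The degree of $G$ is $\sup\{e:\mathrm{cr}_eG\ne0\}$, where $\sup\emptyset=0$. Call $G$ *finite* if it has finite degree and its values are finite $p$-groups. By (1), every functor is generated by its cross effects, and finite functors are finitely generated.

**(F1)** A functor with values in finite-dimensional vector spaces has degree at most $d$ if and only if $\dim G(\mathbb F_p^n)=O(n^d)$. This follows from (1).

**(F2)** If $G$ has finite degree, has finitely generated values, and $G(0)=0$, then $G$ is finite. Indeed, suppose $G[1/p]$ had degree $d\ge1$. Its $d$-th cross effect, as a functor of $d$ variables, would be additive in each variable. It would then be killed by $p$, hence zero. So $G[1/p]=0$.

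**(F3)** Every subfunctor of a finitely generated functor $\mathcal V\to\mathrm{Ab}$ is finitely generated. This is the Lannes–Schwartz Artinian conjecture with coefficients in $\mathbb Z$, proved by Putman–Sam [PS, Theorem B] and Sam–Snowden [SS].

### Lannes' functor

We use the following standard facts [L, HLS, S94, K95, K14]. Put $\bar H=\tilde H^*B\mathbb Z/p$. The functors $T_V$ and $\bar T$ are left adjoint to $H^*BV\otimes-$ and $\bar H\otimes-$.

**(T1)** $T_V$ is exact and commutes with colimits, suspensions and tensor products. The $e$-th cross effect of $V\mapsto T_VM$ is $\bar T^eM$. The functor $\bar T$ commutes with each $R_s$, and $M\in\mathcal U_n$ if and only if $\bar T^{n+1}M=0$.

**(T2)** $M=\mathrm{nil}_sM$ if and only if $T_VM$ vanishes in degrees $<s$ for all $V$. Consequently $\rho_sM(V)=(T_V\mathrm{nil}_sM)^s$ is a subfunctor of $V\mapsto (T_VM)^s$.

**(T3)** If $\rho_sM$ is finite, then $R_sM$ is finitely generated over $\mathcal A$.

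**(T4)** Call a space *$p$-finite* if it has finitely many components, each with finitely many nonzero homotopy groups, all finite $p$-groups. For such a space $Y$, evaluation induces $T_VH^*Y\cong H^*\mathrm{map}(BV,Y)$. For every space $X$ there is a cofiltered diagram of $p$-finite Kan complexes $X_\alpha$ with $\operatorname{colim}H^*X_\alpha\cong H^*X$. See [Mo] and [DG, §2].

By (T1), $d_M(s)\le n$ if and only if $R_j\bar T^{n+1}M=0$ for all $j\le s$. With (T2) this gives
$$d_M(s)=\sup\{e:\ (\bar T^eM)^j\neq0\text{ for some }j\le s\}. \tag{2}$$

## 3. A convergence theorem for $T_V$

We work in the $\infty$-category of functors from $\mathcal V$ to pointed spaces. Limits and colimits of spaces and spectra are homotopy limits and colimits.

Following Dold and Puppe, extend such a functor $F$ to simplicial vector spaces by geometric realization: $F(A)=|F(A_\bullet)|$. This is homotopy invariant in $A$ and preserves colimits in $F$. Let $B$ and $K$ be the standard simplicial vector spaces modelling $K(\mathbb Z/p,1)$ and $K(\mathbb Z/p,2)$. Thus $B_k=\mathbb F_p^k$.

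For $e\ge1$ put $P_e(W)=W^{\wedge e}$, where $W$ is regarded as a set pointed at $0$. Then $P_e(A)=A^{\wedge e}$.

A *cell functor* is a colimit $F$ of a sequence $*=F_0\to F_1\to\cdots$ in which $F_j$ is the cofibre of a map from a finite wedge of functors $S^{j-1}\wedge P_e$ to $F_{j-1}$. The summands $S^j\wedge P_e$ of $F_j/F_{j-1}$ are the *cells* of dimension $j$. We call $F$ *steep* if, for each $r$, only finitely many cells have $e-j\le r$.

A $k$-simplex of $BV$ is a linear map $v:V^*\to B_k$. It gives a linear map $V^*\oplus B_k\to B_k$, namely $(w,b)\mapsto v(w)+b$. Applying $F$ and realizing gives a pairing
$$BV_+\wedge F(V^*\oplus B)\to F(B).$$
By adjunction we obtain a map, natural in $F$ and $V$,
$$\theta_F:\ T_V\tilde H^*F(B)\longrightarrow\tilde H^*F(V^*\oplus B).$$

**Theorem 3.1.** *If $F$ is a steep cell functor, then $\theta_F$ is an isomorphism.*

It would not suffice to assume that $e-j$ is bounded below. The functor $F(W)=BW$ has cells $S^j\wedge P_j$, and $F(B)=K$. But $F(V^*\oplus B)$ is only the null component of $\mathrm{map}(BV,K)$.

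### The Eilenberg–Moore tower

For a cosimplicial pointed space $Y^\bullet$, put
$$h_i(Y^\bullet)=H^*(\mathrm{Tot}_i\,\Sigma^\infty Y^\bullet).$$
These $\mathcal A$-modules form a sequence $0=h_{-1}\to h_0\to h_1\to\cdots$.

The spectrum $\mathrm{Tot}_i\,\Sigma^\infty Y^\bullet$ is the limit of a punctured $(i+1)$-cube. Its $i$-fold suspension is therefore the suspension spectrum of a space, namely the total cofibre of the cube of spaces completed by a point at the initial vertex. So $\Sigma^ih_i$ is unstable.

Let $\mathcal U'$ be the abelian category of $\mathcal A$-modules that become unstable after finitely many suspensions. The formula $T_VM=\Sigma^{-k}T_V\Sigma^kM$ extends $T_V$ to an exact functor on $\mathcal U'$.

This extension preserves sequential colimits whose value lies in $\mathcal U'$. Indeed, if $M=\operatorname{colim}M_i$, then $M$ is the union of the images of the $M_i$. Also $\ker(M_i\to M)$ is the union of the kernels of the maps $M_i\to M_{i'}$. The functor $T_V$ preserves images, kernels and unions of submodules.

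For a pointed space $Z$, let $Z^\bullet$ be the cobar construction, with $Z^k=Z^{\times k}$ and coaugmentation $\Omega Z\to Z^\bullet$. For $Z$ of finite type, $H^*Z^\bullet$ is the simplicial bar construction on $H^*Z$. If $Z$ is also simply connected, the Eilenberg–Moore theorem, in its geometric form [R, Bo], states that
$$\operatorname{colim}_i h_i(Z^\bullet)\cong\tilde H^*\Omega Z. \tag{3}$$

Form $B=\Omega K\to K^\bullet$ in the $\infty$-category of simplicial vector spaces, and define
$$h_i(F)=h_i(F(K^\bullet)).$$
Each $h_i$ takes cofibre sequences of functors to long exact sequences in $\mathcal U'$. There are compatible natural maps $h_i(F)\to\tilde H^*F(B)$.

**Lemma 3.2.** *Let $C=S^j\wedge P_e$.*

*(a) Each $h_i(C)$ vanishes in degrees $<j$, and $\operatorname{colim}_ih_i(C)\cong\tilde H^*C(B)$.*

*(b) The map $h_i(C)\to h_{i+1}(C)$ is zero if $i<e$.*

*(c) For all $i$, the map $T_Vh_i(C)\to T_Vh_{i+1}(C)$ is zero in degrees $<j$.*

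*Proof.* We may assume $j=0$. Let $N_*$ be the normalized chain complex of the simplicial unstable module $\tilde H^*C(K^\bullet)=(\tilde H^*K^\bullet)^{\otimes e}$. The fibre of $\mathrm{Tot}_a\to\mathrm{Tot}_{a-1}$ has cohomology $\Sigma^{-a}N_a$.

(a) The spectrum $\Sigma^\infty Y^{\wedge e}$ is a natural retract of $\Sigma^\infty Y^{\times e}$. Hence $N_a$ is a summand of $\tilde H^*(K^{\times e})^{\otimes a}$, which vanishes in degrees $<2a$. This gives the first assertion. The second follows from (3) for $Z=K^{\times e}$.

For (b) and (c), put $D_a=\operatorname{im}(h_a(C)\to h_{a+1}(C))$, so that $D_{-1}=0$. The derived exact couple of the tower gives exact sequences in $\mathcal U'$
$$D_{a-1}\to D_a\to\Sigma^{-a}H_a(N). \tag{4}$$
By the Eilenberg–Zilber and Künneth theorems,
$$H_*(N)\cong\big(\mathrm{Tor}^{H^*K}_{>0}(\mathbb F_p,\mathbb F_p)\big)^{\otimes e}.$$
Thus $H_a(N)=0$ for $a<e$, and (4) proves (b).

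By (T1) and (T4), $T_VH_*(N)$ is given by the same formula with $H^*\mathrm{map}(BV,K)$ in place of $H^*K$. The augmentation of this algebra factors through the cohomology of the null component, which is a direct factor. So Tor can be computed over that factor. The factor is connected, so $\mathrm{Tor}_a$ vanishes in degrees $<a$. Hence $T_V\Sigma^{-a}H_a(N)$ vanishes in negative degrees. By (4) and induction, so does $T_VD_i$. This proves (c). ∎

The nilpotence of Tor used in (c) is due to Schwartz; see [S94].

**Proposition 3.3.** *Let $F$ be a steep cell functor whose cells all have dimension at least $n$. Then $T_V\tilde H^*F(B)$ vanishes in degrees $<n$.*

*Proof.* We first show that
$$\operatorname{colim}_ih_i(F)\cong\tilde H^*F(B). \tag{5}$$
This holds for each $F_N$ by Lemma 3.2(a) and the five lemma. By the same lemma, $h_i(F_{N'}/F_N)$ vanishes in degrees $\le N$ for $N'\ge N$. The spectrum $\mathrm{Tot}_i\Sigma^\infty(F/F_{N'})(K^\bullet)$ is $(N'-i)$-connected. Taking $N'$ large, we see that $h_i(F/F_N)$ vanishes in degrees $\le N$ for every $i$. So does $\tilde H^*(F/F_N)(B)$, and (5) follows.

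Next we record a consequence of the exact sequence of $F_j/F_{j-1}\to F/F_{j-1}\to F/F_j$.

> $(*)$ Let $t$ be an exact functor on $\mathcal U'$. Suppose that $th_a(C)\to th_{a+1}(C)$ is zero for every cell $C$ of dimension $j$. Then the image of $th_a(F/F_{j-1})$ in $th_{a+1}(F/F_{j-1})$ lies in the image of $th_{a+1}(F/F_j)$.

Fix $i$. By steepness, choose $N$ such that every cell of dimension $j>N$ has $e\ge i+j$.

*Cells of dimension above $N$.* For $j>N$, Lemma 3.2(b) lets us apply $(*)$ with $t$ the identity and $a=i+j-1$. It follows that, for every $N'>N$, the image of
$$h_{i+N}(F/F_N)\longrightarrow\tilde H^*(F/F_N)(B) \tag{6}$$
lies in the image of $\tilde H^*(F/F_{N'})(B)$. The latter module vanishes in degrees $\le N'$. Since $N'$ is arbitrary, the map (6) is zero.

*Cells of dimension at most $N$.* Fix $q<n$ and put $tM=(T_VM)^q$. By Lemma 3.2(c), $(*)$ applies to this $t$ for all $a$ and $j$. Apply it for $j=1,\dots,N$. The image of $th_i(F)$ in $t\tilde H^*F(B)$ then lies in the image of $th_{i+N}(F/F_N)$. That image is zero because (6) is zero.

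So $th_i(F)\to t\tilde H^*F(B)$ is zero for every $i$. Since $t$ preserves the colimit (5), we get $t\tilde H^*F(B)=0$. ∎

*Proof of Theorem 3.1.* For $F=P_1$ we have $V^*\oplus B\simeq\mathrm{map}(BV,B)$, and the pairing is evaluation. So $\theta_{P_1}$ is an isomorphism by (T4). By (T1), the same holds for $S^j\wedge P_e$, and then for each $F_N$ by the five lemma.

The functor $F/F_N$ is steep, with cells of dimension $>N$. The target of $\theta_{F/F_N}$ vanishes in degrees $\le N$ by connectivity. Its source vanishes there by Proposition 3.3. Hence $\theta_F$ is an isomorphism in degrees $<N$, for every $N$. ∎

We also need the known compatibility of $T_V$ with loop spaces (compare [DS]).

**Lemma 3.4.** *Let $Y,Z$ be simply connected pointed spaces of finite type. Suppose that a map $BV_+\wedge Y\to Z$ induces an isomorphism $T_V\tilde H^*Z\cong\tilde H^*Y$. Then the associated map $BV_+\wedge\Omega Y\to\Omega Z$ induces an isomorphism $T_V\tilde H^*\Omega Z\cong\tilde H^*\Omega Y$.*

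*Proof.* The diagonal of $BV$ gives a map $BV_+\wedge Y^\bullet\to Z^\bullet$ compatible with the coaugmentations. It induces isomorphisms $T_VH^*Z^k\cong H^*Y^k$, because $T_V$ preserves tensor products. By exactness it induces isomorphisms $T_Vh_i(Z^\bullet)\cong h_i(Y^\bullet)$. Now pass to the colimit using (3). ∎

## 4. The counterexamples

Fix an admissible $\phi$. It is nondecreasing and $\phi(0)=0$. If $\phi(t)>t$, then $\phi(j)\ge(t+1)\lfloor j/t\rfloor$. Hence
$$\phi(j)-j\to\infty. \tag{7}$$

**Lemma 4.1.** *Let $E$ be a functor from $\mathcal V$ to pointed connected simple spaces. Suppose that each $\pi_jE$ is finite of degree at most $\phi(j)$. Then $\tilde H_t(E;\mathbb F_p)$ and $\tilde H_t(E;\mathbb Z)$ are finite of degree at most $\phi(t)$.*

*Proof.* The Serre spectral sequences of the Postnikov tower give
$$\dim H_t(E(\mathbb F_p^n);\mathbb F_p)\le\dim H_t\Big(\prod_{j\le t}K(\pi_jE(\mathbb F_p^n),j);\mathbb F_p\Big).$$
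By (1), $\pi_jE(\mathbb F_p^n)$ is a sum of $O(n^{\phi(j)})$ cyclic groups, taken from a finite list independent of $n$. Split the product accordingly into Eilenberg–Mac Lane spaces of cyclic groups.

A Künneth summand in degree $t$ involves the reduced homology of a set of factors, with homotopy in dimensions $j_1,\dots,j_r$ satisfying $\sum j_a\le t$. Each such set contributes a bounded dimension. For given $j_1,\dots,j_r$, the number of such sets is $O(n^{\sum\phi(j_a)})$, which is $O(n^{\phi(t)})$ by superadditivity. Now (F1) gives the assertion for $\mathbb F_p$.

The groups $\tilde H_t(E(W);\mathbb Z)$ are finite $p$-groups by Serre's theorem. Moreover $\mathrm{cr}_e\tilde H_t(E;\mathbb Z)\otimes\mathbb F_p$ embeds in $\mathrm{cr}_e\tilde H_t(E;\mathbb F_p)$. This gives the integral assertion. ∎

**Proposition 4.2.** *Let $s\ge1$, and let $A$ be a finite functor with $A(0)=0$ and $\deg A\le\phi(s)$. There is a steep cell functor $F$, with cells of dimension at least $s+1$, such that $\pi_{s+1}F\cong A$ and each $\pi_{j+1}F$ is finite of degree at most $\phi(j)$.*

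*Proof.* We first describe how to attach cells. The functor $P_e$ is the total cofibre of the cube of representable functors $W\mapsto\mathrm{Hom}(\mathbb F_p^S,W)_+$, for $S\subset\{1,\dots,e\}$. By Yoneda's lemma, $\mathrm{Map}(P_e,F')$ is the total fibre of the cube $S\mapsto F'(\mathbb F_p^S)$. The maps of this cube are compatibly split. So, if $F'$ has simply connected values and $j\ge2$,
$$[S^j\wedge P_e,F']=\mathrm{cr}_e\pi_jF'.$$
Attaching a cell along $x\in\mathrm{cr}_e\pi_jF'$ attaches ordinary $(j+1)$-cells to each $F'(W)$. It leaves the lower homotopy functors unchanged and divides $\pi_jF'$ by the subfunctor generated by $x$.

Put $F_j=*$ for $j\le s$. Choose finitely many generators of $A$ in its cross effects, and let $F_{s+1}$ be the corresponding wedge of functors $S^{s+1}\wedge P_e$. Then $\pi_{s+1}F_{s+1}$ is a finite sum of functors $\tilde{\mathbb Z}[W^{\wedge e}]$, each generated by one element, and it maps onto $A$. The kernel vanishes at $0$ and is finitely generated by (F3). Attach finitely many cells to kill it. This gives $F_{s+2}$, with $\pi_{s+1}F_{s+2}\cong A$.

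Suppose that $F_j$ has been constructed, with $j\ge s+2$, and that $\pi_iF_j$ is finite of degree at most $\phi(i-1)$ for $2\le i<j$. We claim that $\pi_jF_j$ is finitely generated. Let $\tau_{<j}$ denote Postnikov truncation. The relative Hurewicz theorem gives a natural exact sequence
$$H_{j+1}(\tau_{<j}F_j;\mathbb Z)\to\pi_jF_j\to H_j(F_j;\mathbb Z).$$
The left term is finite by Lemma 4.1. The right term is a subfunctor of the functor of cellular $j$-chains, which is finitely generated. The claim follows from (F3).

Let $I\subset\pi_jF_j$ be the subfunctor generated by all $\mathrm{cr}_e\pi_jF_j$ with $e>\phi(j-1)$. By (F3), finitely many elements of these cross effects generate $I$. Attach cells along them to obtain $F_{j+1}$. Since $\mathrm{cr}_e$ is exact, $\pi_jF_{j+1}=\pi_jF_j/I$ has degree at most $\phi(j-1)$. It is finite by (F2). This completes the induction.

Let $F=\operatorname{colim}F_j$. It has finitely many cells in each dimension. For $j\ge s+2$, its cells of dimension $j+1$ have $e>\phi(j-1)$. By (7), $F$ is steep. ∎

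**Theorem 4.3.** *Let $s\ge1$, and let $G:\mathcal V\to\mathcal V$ be a functor with $G(0)=0$ and $\deg G\le\phi(s)$. There is an $s$-connected loop space $X$ of finite type such that:*

- *$\tilde H^*X=\mathrm{nil}_s\tilde H^*X$ and $\rho_sH^*X\cong G$;*
- *for every $j$, the functor $\rho_jH^*X$ is finite of degree at most $\phi(j)$.*

*Proof.* Apply Proposition 4.2 to $A(W)=G(W^*)^*$. Put $E=\Omega F$ and
$$X=\Omega F(B).$$
The spaces $F(B)$ and $F(V^*\oplus B)$ have finite type. The first is $(s+1)$-connected and the second is $s$-connected. Looping commutes with realization of simplicial connected pointed spaces, so $\Omega F(V^*\oplus B)\simeq E(V^*\oplus B)$. Theorem 3.1 and Lemma 3.4 therefore give an isomorphism, natural in $V$,
$$T_V\tilde H^*X\cong\tilde H^*E(V^*\oplus B). \tag{8}$$

Consider the skeletal spectral sequence in mod $p$ homology,
$$\tilde H_tE(W\oplus\mathbb F_p^k)\Longrightarrow\tilde H_{k+t}E(W\oplus B).$$
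By Lemma 4.1, $\dim\tilde H_tE(\mathbb F_p^{n+k})=O(n^{\phi(t)})$. Hence $\dim\tilde H_jE(\mathbb F_p^n\oplus B)=O(n^{\phi(j)})$. By (8) and (F1), the functor $V\mapsto(T_VH^*X)^j$ is finite of degree at most $\phi(j)$. The same is true of its subfunctor $\rho_jH^*X$.

The values of $E$ are $(s-1)$-connected, so (8) vanishes in degrees $<s$. By (T2), $\tilde H^*X=\mathrm{nil}_s\tilde H^*X$.

Finally, the two face maps $W\oplus B_1\to W\oplus B_0$ coincide. The spectral sequence therefore gives $\tilde H_sE(W\oplus B)\cong\tilde H_sE(W)\cong A(W)$. Thus $\rho_sH^*X(V)\cong A(V^*)^*=G(V)$. ∎

*Proof of Theorem A.* For each $s$ with $\phi(s)>0$, let $X_s$ be the space given by Theorem 4.3 for $G(V)=V^{\otimes\phi(s)}$. Put $X=\bigvee_sX_s$.

Since $X_s$ is $s$-connected, $X$ is simply connected of finite type, and $\tilde H^*X=\bigoplus_s\tilde H^*X_s$. This module is nilpotent. For $j\ge1$,
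$$\rho_jH^*X=\bigoplus_{s\le j}\rho_jH^*X_s.$$
This functor is finite of degree at most $\phi(j)$. When $\phi(j)>0$, the summand $s=j$ has degree exactly $\phi(j)$. So $w_X=\phi$, and each $R_jH^*X$ is finitely generated by (T3). ∎

By (2), the indecomposable quotient of $\tilde H^*X$ also has a finite-valued profile. So these spaces also refute the conjecture in the form stated as Conjecture 2 of [CGPS].

## 5. The growth inequality

This section is independent of Sections 3 and 4. By (2), Theorem B follows from the next statement.

**Theorem 5.1.** *Let $X$ be any space, let $M=H^*X$, and let $e\ge1$. If $(\bar T^{pe}M)^j=0$ for $s\le j\le ps$, then $(\bar T^eM)^s=0$.*

*Proof.* With $X_\alpha$ as in (T4), put
$$C(V)=\operatorname{colim}_\alpha C^*(\mathrm{map}(BV,X_\alpha);\mathbb F_p).$$
This is a cochain complex of functors from $\mathcal V$ to vector spaces, with $H^*C(V)=T_VM$.

Let $\mathsf W$ be the standard free resolution of $\mathbb F_p$ over $\mathbb F_p[\mathbb Z/p]$, with one generator $u_i$ in each cohomological degree $-i\le 0$. Steenrod's construction on cochains is natural in the space. It therefore gives a natural chain map
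$$\mu:\mathsf W\otimes_{\mathbb Z/p}C^{\otimes p}\to C.$$
For a cocycle $x$ of degree $s$, the cocycle $\mu(u_{(p-1)s}\otimes x^{\otimes p})$ represents a nonzero scalar multiple of $\mathcal P^0[x]$, or of $\mathrm{Sq}^0[x]$ if $p=2$. On the cohomology of spaces this operation is the identity. See [Ma, §§2, 7, 8].

Let $L_e(V)=\tilde{\mathbb F}_p[V^{\wedge e}]$. Then $\mathrm{Hom}(L_e,G)=\mathrm{cr}_eG$, so $L_e$ is projective. Also $L_e^{\otimes p}=L_{pe}$.

Represent a given class of $(\bar T^eM)^s=\mathrm{cr}_eH^sC$ by a cocycle $x\in\mathrm{cr}_eC^s$. It defines a chain map $L_e[-s]\to C$ sending the universal element $\iota\in L_e(\mathbb F_p^e)$ to $x$. Composing with $\mu$ gives a chain map
$$f:\ D=\mathsf W\otimes_{\mathbb Z/p}(L_e[-s])^{\otimes p}\longrightarrow C.$$
Here $D^j\cong L_{pe}$ for $j\le ps$, and $D^j=0$ for $j>ps$. By hypothesis, $\mathrm{Hom}(D^j,H^jC)=0$ for all $j\ge s$.

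We construct maps $k^j:D^j\to C^{j-1}$ with $f^j=dk^j+k^{j+1}d$ for $j\ge s$, by descending induction. Put $k^j=0$ for $j>ps$. Given $k^{j+1}$, the map $f^j-k^{j+1}d$ takes values in cocycles. Its composite to $H^jC$ is zero, so it takes values in coboundaries. Since $D^j$ is projective, it lifts to a map $k^j$.

Thus $f$ is zero on $H^s$. But $f$ sends the cocycle $u_{(p-1)s}\otimes\iota^{\otimes p}$ to a representative of a nonzero scalar multiple of $[x]$. Hence $[x]=0$. ∎

The spaces of Theorem A with $\phi(s)=2s$ give equality in Theorem B for every $s$.

## 6. The threshold

The next proposition is [CGPS, Theorem 1.4] without its hypotheses on $X$. The proof is the $K(\mathbb Z/p,2)$ argument of [GS, CGPS], carried out with spectra. We include it so that Theorem C holds for all spaces. It uses the known fact that $H^*K$ is reduced [CGPS, §5]. Equivalently, every nonzero class in $\tilde H^*K$ is detected by some map $BV\to K$.

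**Proposition 6.1.** *If $M=H^*X$ is not locally finite, then $d_X(s)-s$ is not bounded above.*

*Proof.* Suppose it is bounded above. Since $\bar TM\neq0$, formula (2) lets us choose $(e,j)$ with $e\ge1$, $(\bar T^eM)^j\ne0$, and $e-j$ maximal. Then
$$\bar T^{e-1+k}M\text{ vanishes in degrees }<j+k-1\qquad(k\ge1). \tag{9}$$

With $X_\alpha$ as in (T4), define a contravariant functor to spectra by
$$S(V)=\lim_\alpha\big(\Sigma^\infty_+\mathrm{map}(BV,X_\alpha)\big)^\wedge_p.$$
Let $S_m$ be its $m$-th cross effect, a summand of $S(\mathbb F_p^m)$.

We need a Hurewicz theorem: *if $\bar T^mM$ vanishes in degrees $<n$, then $\pi_iS_m=0$ for $i<n$, and $\pi_nS_m$ maps onto the dual of $(\bar T^mM)^n$.*

To prove it, write $S_m=\lim(Y_\alpha)^\wedge_p$, where the $Y_\alpha$ are connective spectra of finite type with $\operatorname{colim}H^*Y_\alpha=\bar T^mM$. Cofiltered limits of profinite abelian groups are exact and have no higher derived functors. So the Atiyah–Hirzebruch spectral sequences have a limit
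$$\lim_\alpha H_a(Y_\alpha;\pi_b\mathbb S\otimes\mathbb Z_p)\Longrightarrow\pi_{a+b}S_m.$$
The group $\lim H_a(Y_\alpha;\mathbb F_p)$ is dual to $(\bar T^mM)^a$, so it vanishes for $a<n$. The same then holds with coefficients in a finite $p$-group or in $\mathbb Z_p$. Hence $\pi_iS_m=0$ for $i<n$, and $\pi_nS_m=\lim H_n(Y_\alpha;\mathbb Z_p)$. This group maps onto $\lim H_n(Y_\alpha;\mathbb F_p)$ by the Bockstein sequence.

Evaluation gives a natural map from $S(V)$ to the function spectrum $\mathrm{Map}(BV_+,S(0))$. Any map of spectra $Y\to S(0)$ induces an $\mathcal A$-linear map $M\to H^*Y$.

Choose $\xi\in\pi_jS_e$ with nonzero image in the dual of $(\bar T^eM)^j$. It gives a stable map $g:\Sigma^jB^{\wedge e}\to S(0)$. The induced map $g^*:M\to\Sigma^j\bar H^{\otimes e}$ is adjoint to that image, so it is nonzero.

Consider the cosimplicial spectrum $[k]\mapsto S(\mathbb F_p^{e-1}\oplus B_k)$. Take its cross effect in the first $e-1$ coordinates, and split off the constant summand given by $0\to B\to0$. Call the result $Z^\bullet$. Since $[k]\mapsto B(B_k)$ realizes to $K$, evaluation gives a map
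$$\mathrm{Tot}\,Z^\bullet\to\mathrm{Map}(B^{\wedge(e-1)}\wedge K,\ S(0)).$$

We have $\mathrm{Tot}_1Z^\bullet=\Omega S_e$. The fibre of $\mathrm{Tot}_k\to\mathrm{Tot}_{k-1}$ is $\Omega^kS_{e-1+k}$, and its homotopy group $\pi_{j-2}$ vanishes by (9). So $\xi$ lifts to $\pi_{j-1}\mathrm{Tot}\,Z^\bullet$. Therefore $g$ extends, along $\Sigma B\to K$, over $\Sigma^{j-1}B^{\wedge(e-1)}\wedge K$.

The extension induces a nonzero map $M\to\Sigma^{j-1}\bar H^{\otimes(e-1)}\otimes\tilde H^*K$. This map stays nonzero after restriction along some $BV\to K$. Since $\tilde H^*BV$ is a sum of modules $\bar H^{\otimes k}$ with $k\ge1$, adjunction gives $(\bar T^{e-1+k}M)^{j-1}\ne0$ for some $k\ge1$. This contradicts (9). ∎

*Proof of Theorem C.* By Theorem B, $d_X(p^ks)/p^ks\ge d_X(s)/s$ for all $k\ge 0$ and $s\ge 1$. Hence
$$\sigma(X)=\sup_{s\ge1}\frac{d_X(s)}s.$$

(1) If $H^*X$ is locally finite, then $\sigma(X)=0$. Otherwise, Proposition 6.1 gives $s\ge1$ with $d_X(s)>s$, so $\sigma(X)>1$.

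(2) By (1), no slope lies in $(0,1]$. A point has slope $0$. Theorem A with $\phi(s)=\lfloor cs\rfloor$ gives any finite slope $c>1$, and $\phi(s)=s^2$ gives slope $\infty$.

(3) Since $d_X(0)$ is finite, Theorem B gives $d_X(0)=0$. Put $\phi(0)=0$ and, for $s\ge1$,
$$m(s)=\max_{1\le i\le s}\frac{d_X(i)}i,\qquad\phi(s)=\lfloor s\,m(s)\rfloor.$$
Then $\phi\ge d_X$. Since $m$ is nondecreasing, $\phi$ is superadditive. By (1), it is admissible.

Given $s\ge1$, let $i$ attain the maximum $m(s)$, and choose $k$ with $p^ki\le s<p^{k+1}i$. Theorem B gives
$$p\,d_X(s)\ \ge\ p^{k+1}d_X(i)\ \ge\ \frac{s\,d_X(i)}i\ \ge\ \phi(s).\qquad ∎$$
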